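\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}
\newcommand{\CE}{\mathcal E}
\newcommand{\CN}{\mathcal N}
\newcommand{\rel}[1]{\mathrel{\mathcal R_{#1}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Open Bisimulation and the Query Complexity\\ of Testing Quantum Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to universal constant factors, how many uses of an unknown quantum channel are needed to decide between two hypotheses with bounded error. The hypotheses may be arbitrary compact convex sets of channels, or of multi-round interactive processes. The answer is the reciprocal of the defect of an approximate open bisimulation, a quantity that involves a single use. Parallel tests attain it, so adaptivity, interleaving and indefinite causal order save at most a constant factor. We also determine, up to constants, the minimax error in estimating any affine parameter of a convex family of processes.
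\end{abstract}

\section{Introduction}

Certifying a gate, detecting an eavesdropper and sensing a weak field are instances of one task. An observer has access to an unknown quantum device and must decide which of two hypotheses it satisfies. The \emph{query complexity} of the task is the number of uses of the device needed to bring the error probability down to $1/3$. If the device merely emits one of two states, with fidelity $F$, this number is $\Theta(1/(1-F))$; see \cite{Cheng}. In classical statistics, a theorem of Le Cam and Birg\'e \cite{LeCam,Birge} adds that two convex sets of distributions are essentially no harder to separate than their closest pair.

A device that accepts input is much harder to analyse, because the observer can entangle the inputs and feed outputs back. Ac\'{\i}n \cite{Acin} showed that finitely many queries distinguish two different unitary channels perfectly. Duan, Feng and Ying \cite{DFY} characterised all pairs of channels with this property. Harrow et al.\ \cite{HHLW} found a pair for which adaptivity is indispensable at zero error, and Bavaresco et al.\ \cite{BMQ} showed that tests with indefinite causal order can do strictly better than adaptive ones. For bounded error, Nuradha and Wilde \cite{NW} obtained bounds that match for classical and classical-quantum channels, but not for general channels. Further lower bounds are given in \cite{YF,HMNW}. To the best of our knowledge, two basic questions have remained open, even for a single pair of channels. What is the query complexity, up to a constant factor? Can adaptivity reduce it by more than a constant factor? The diamond distance $\eta$ places it only between $\Omega(1/\eta)$ and $O(1/\eta^2)$.

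The obstacle is the quantification over all contexts in which the device can be placed. Deng and Feng \cite{DF} removed such a quantification for exact equivalence in the process calculus qCCS. Their \emph{open bisimulation} requires related configurations to leave the environment in the same state. Their key idea is to split the rest of the definition into closure under the super-operators of the environment and a \emph{ground} condition about a single step. They prove that this local notion is sound and complete for a contextual equivalence.

We use a quantitative form of this idea. Equality of the two environment states is relaxed to a lower bound on their fidelity. This relation is still closed under super-operators, and the ground condition now says that one use of the device lowers the bound only slightly. Up to a factor of two, the least possible loss is the value $\Delta$ of a convex program, which we call the \emph{defect}. For any two compact convex sets of processes, we show that the defect is
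\begin{enumerate}[(i)]
\item \emph{sound}: every test with error at most $1/3$ makes more than $1/(100\Delta)$ queries, whatever its causal structure;
\item \emph{complete}: for every $0<\delta\le1/3$, some parallel test with at most $7200\ln(1/\delta)/\Delta$ queries has error at most $\delta$.
\end{enumerate}
This answers both questions, and extends the Le Cam--Birg\'e theorem, for identical copies, to quantum processes. The constants do not depend on the dimensions or on the number of rounds in a process. For two channels, the query complexity is
\[
\Theta\Big(1\big/\min_{V_0,V_1}\|I-V_1^\dag V_0\|\Big),
\]
where $V_0,V_1$ range over their Stinespring isometries with a common ancilla. The main work is in (ii), which turns a single failure of the ground condition into a test that works for all members of both sets.

Section~\ref{sec:pre} collects the facts that we take from the literature, and Section~\ref{sec:model} sets up processes and tests. Section~\ref{sec:open} introduces approximate open bisimulations, proves soundness and completeness, and derives the result on estimation. Section~\ref{sec:ex} works out some examples. Section~\ref{sec:con} compares the results and methods with earlier work.

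\section{Preliminaries on quantum mechanics}\label{sec:pre}

Unless another source is named, the facts in this section can be found in \cite{Watrous}.

\subsection{Basic linear algebra}

All spaces are finite-dimensional, and inner products are conjugate-linear in the first argument. The operators between two given spaces form a Hilbert space under $\ip{x}{y}=\tr(x^\dag y)$, with norm $\|\cdot\|_2$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_1$ for the trace norm, and $\re X=(X+X^\dag)/2$. If a sesquilinear form satisfies $|B(\psi,\psi)|\le\epsilon$ for all unit vectors $\psi$, then by polarisation $|B(\phi,\psi)|\le2\epsilon$ for all unit vectors $\phi,\psi$.

Let $P,Q\ge0$ be operators on the same space. We call $Z$ an \emph{overlap} of $(P,Q)$ if the following equivalent conditions hold:
\begin{enumerate}[(i)]
\item $\begin{pmatrix}P&Z\\Z^\dag&Q\end{pmatrix}\ge0$;
\item $Z=\sqrt P\,C\sqrt Q$ for some $C$ with $\|C\|\le1$;
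\item $P=v_0v_0^\dag$, $Q=v_1v_1^\dag$ and $Z=v_0v_1^\dag$ for some operators $v_0,v_1$ with a common domain.
\end{enumerate}

We use the minimax theorem in the following form \cite{Sion}. Let $X$ be convex, let $Y$ be compact and convex, and let $h:X\times Y\to\mathbb R$ be continuous, convex in $x$ and concave in $y$. Then $\inf_x\max_y h=\max_y\inf_x h$.

\subsection{Basic quantum mechanics}

A \emph{state} is a positive operator of trace one, and $[\psi]$ abbreviates $|\psi\rangle\langle\psi|$. A \emph{super-operator}, or \emph{channel}, is a completely positive trace-preserving map. The \emph{fidelity} is $F(\sigma,\tau)=\|\sqrt\sigma\sqrt\tau\|_1$. It does not decrease when the same super-operator is applied to both arguments. By Uhlmann's theorem, any two states have purifications $\psi,\phi$ with $|\ip{\phi}{\psi}|$ equal to their fidelity.

Two variational formulae are needed. Since $F(xx^\dag,yy^\dag)=\|y^\dag x\|_1$, condition (ii) gives
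\begin{equation}\label{eq:fid}
F(K_0PK_0^\dag,\,K_1QK_1^\dag)=\max_Z\,\re\tr(K_0ZK_1^\dag)=\max_Z\,|\tr(K_0ZK_1^\dag)|,
\end{equation}
where $Z$ ranges over the overlaps of $(P,Q)$. The second formula is Alberti's:
\begin{equation}\label{eq:alberti}
2F(\sigma,\tau)=\inf_{G>0}\big(\tr(G\sigma)+\tr(G^{-1}\tau)\big).
\end{equation}

\section{A model of processes and tests}\label{sec:model}

\subsection{Processes and probes}

Fix input spaces $A_1,\dots,A_r$ and output spaces $B_1,\dots,B_r$. A \emph{process} is a sequence of $r$ channels linked by a private memory. In round $j$ it receives $A_j$ and returns $B_j$. One run through all the rounds is a \emph{session}, and counts as one query. Channels are the case $r=1$.

A process is represented by its Choi operator $J$ on $\CH=\bigotimes_j(A_j\otimes B_j)$, obtained by supplying half of $\sum_i|ii\rangle$ to each input. Put $D=\prod_j\dim A_j$. By \cite{GW,CDP}, the set of these operators has the form
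\[
\CP=\{J\in\CL : J\ge0,\ \tr J=D\},
\]
where $\CL$ is a real linear space of Hermitian operators that contains $I$. For channels, $\CL$ is defined by $\tr_BJ\in\mathbb R I$. Our main results use nothing about $\CP$ beyond this form.

\begin{definition}
A \emph{probe} is an operator $\rho\ge0$ on $\CH$ with $\tr(\rho J)=1$ for all $J\in\CP$. The set of probes is denoted by $\CK$.
\end{definition}

The set $\CK$ is convex and contains $I/D$. It is compact, because $\CP$ contains a multiple of $I$. Each probe $\rho$ is realised by an observer who interacts with one session through isometries and ends up holding the state $\sqrt\rho J\sqrt\rho$ \cite{CDP}. For channels the probes are the operators $\sigma\otimes I$ with $\sigma$ a state on $A$, and the observer simply inputs half of a pure state.

\begin{lemma}\label{lem:dual}
For every Hermitian $M$ on $\CH$,
\[
\max_{\rho\in\CK}\tr(\rho M)=\min\{\tr(Y)/D : Y\in\CL,\ Y\ge M\}.
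\]
In particular, if $M\ge0$, $\kappa>0$ and $\tr(\rho M)\le\kappa$ for all probes $\rho$, then $M\le\kappa J$ for some $J\in\CP$.
\end{lemma}
\begin{proof}
As $I\in\CL$, the set $\CP$ spans $\CL$. So $\rho\ge0$ is a probe exactly when $\tr(\rho Y)=\tr(Y)/D$ for all $Y\in\CL$. The two sides are therefore dual semidefinite programs. They have the strictly feasible points $\rho=I/D$ and $Y=(\|M\|+1)I$, so their values agree and are attained.

For the last claim, take an optimal $Y$, add a nonnegative multiple of $I$ to make its trace $\kappa D$, and divide by $\kappa$.
\end{proof}

An observer may also enter a session holding a quantum register.

\begin{definition}
An \emph{environment} consists of Hilbert spaces $R,R'$ and a linear map $\psi\mapsto K_\psi$ from $R$ to the operators $\CH\to R'$, such that $K_\psi^\dag K_\psi$ is a probe for every unit vector $\psi$. Its interaction with $J\in\CP$ is the linear map $\Phi_J$ given by
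\[
\Phi_J(|\psi\rangle\langle\phi|)=K_\psi JK_\phi^\dag.
\]
\end{definition}

The map $\Phi_J$ is completely positive, and polarisation gives
\begin{equation}\label{eq:iso}
\tr(K_\psi JK_\phi^\dag)=\ip{\phi}{\psi}.
\end{equation}
So $\Phi_J$ is a super-operator. If $J$ represents a channel $\CN$, the basic example is $\Phi_J=\mathrm{id}\otimes\CN$.

\subsection{Tests}

\begin{definition}
An \emph{$n$-query test} is a pair of positive operators $(\omega_0,\omega_1)$ on $\CH^{\otimes n}$ such that
\[
\tr\big((\omega_0+\omega_1)J^{\otimes n}\big)=1\qquad\text{for all }J\in\CP.
\]
On $J$ it answers $b$ with probability $\tr(\omega_bJ^{\otimes n})$. It is \emph{parallel} if $\omega_0+\omega_1$ is a convex combination of tensor products of $n$ probes.
\end{definition}

The first notion is deliberately broad. It includes adaptive observers with unlimited quantum memory, observers who interleave the rounds of different sessions, and the tests with indefinite causal order of \cite{BMQ}.

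The second notion is narrow. The sessions are run by separate observers, who share an entangled state but do not communicate before the final measurement. For channels, such a test prepares one state, applies all $n$ copies at once, and measures. Our bounds apply to every class of tests between these two.

\begin{definition}
Let $\CS_0,\CS_1\subseteq\CP$. A test \emph{separates} them with error $\delta$ if, for $b=0,1$ and every $J\in\CS_b$, it answers $b$ with probability at least $1-\delta$. The least number of queries of such a test is $Q_\delta(\CS_0,\CS_1)$, which is $\infty$ if there is none. The least number for a parallel test is $Q^{\rm par}_\delta(\CS_0,\CS_1)$.
\end{definition}

\section{Approximate open bisimulations}\label{sec:open}

For a real number $t$ and states $\sigma_0,\sigma_1$ on the same space, write $\sigma_0\rel t\sigma_1$ if $F(\sigma_0,\sigma_1)\ge t$. We think of $\sigma_b$ as what the observer holds under hypothesis $b$. Then $\mathcal R_1$ is the equality of environment states required in \cite{DF}.

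\begin{definition}\label{def:open}
Processes $J_0,J_1$ are \emph{$\epsilon$-open bisimilar} if, for every $t$, the relation $\sigma_0\rel t\sigma_1$ implies
\[
\Phi_{J_0}(\CE(\sigma_0))\ \rel{t-\epsilon}\ \Phi_{J_1}(\CE(\sigma_1))
\]
for every super-operator $\CE$ and every environment on the output space of $\CE$.
\end{definition}

Each $\mathcal R_t$ is closed under super-operator application. As in \cite{DF}, it therefore suffices to check the \emph{ground condition}, in which $\CE$ is the identity.

\subsection{A proof technique}

The ground condition still quantifies over environments. We show that a single operator certifies it.

\begin{definition}[Defect]
The \emph{defect} of an overlap $Z$ of two processes is $\max_{\rho\in\CK}|1-\tr(\rho Z)|$. We write $\Delta(J_0,J_1)$ for the least defect of an overlap of $(J_0,J_1)$. For nonempty compact sets of processes we put
\[
\Delta(\CS_0,\CS_1)=\min_{J_0\in\CS_0,\ J_1\in\CS_1}\Delta(J_0,J_1).
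\]
\end{definition}

The triples $(J_0,J_1,Z)$ with $J_0,J_1\in\CP$ and $Z$ an overlap form a compact convex set, on which the defect is continuous and convex. Hence the minima are attained, and $\Delta(J_0,J_1)$ is jointly convex. The overlaps $Z=0$ and $Z=J$ show that $\Delta\le1$ and $\Delta(J,J)=0$.

\begin{proposition}\label{prop:cert}
Any two processes $J_0,J_1$ are $2\Delta(J_0,J_1)$-open bisimilar.
\end{proposition}
\begin{proof}
An environment can be extended by an idle register, by putting $K_{e\otimes\psi}=e\otimes K_\psi$. The extension is an environment because $\CK$ is convex, and its interaction with $J$ is $\mathrm{id}\otimes\Phi_J$. By Uhlmann's theorem and closure under the partial trace, it is enough to check the ground condition for pure states $[\psi_0],[\psi_1]$.

Let $Z$ have defect $\Delta=\Delta(J_0,J_1)$. The form $B(\phi,\psi)=\ip{\phi}{\psi}-\tr(K_\psi ZK_\phi^\dag)$ satisfies $|B(\psi,\psi)|\le\Delta$ on unit vectors, so $|B(\psi_1,\psi_0)|\le2\Delta$. By \eqref{eq:fid},
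\[
F\big(\Phi_{J_0}[\psi_0],\Phi_{J_1}[\psi_1]\big)\ge|\tr(K_{\psi_0}ZK_{\psi_1}^\dag)|\ge|\ip{\psi_1}{\psi_0}|-2\Delta.\qedhere
\]
\end{proof}

The converse holds uniformly over convex sets: one environment and one pair of states exhibit a loss of $\Delta$ for every pair of processes.

\begin{proposition}\label{prop:witness}
Let $\CS_0,\CS_1\subseteq\CP$ be nonempty, compact and convex, and let $\Delta=\Delta(\CS_0,\CS_1)$. There are an environment and unit vectors $\psi_0,\psi_1$, with $f=\ip{\psi_0}{\psi_1}\in[0,1]$, such that
\[
F\big(\Phi_{J_0}[\psi_0],\Phi_{J_1}[\psi_1]\big)\le f-\Delta\qquad\text{for all }J_0\in\CS_0,\ J_1\in\CS_1.
\]
\end{proposition}
\begin{proof}
Let $\mathcal Z$ be the set of all overlaps of pairs in $\CS_0\times\CS_1$. Let $\mathcal X$ be the convex hull of the pairs $(c,c\rho)$ with $c\in\mathbb C$, $|c|=1$ and $\rho\in\CK$. Both sets are compact and convex, and
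\[
\Delta=\min_{Z\in\mathcal Z}\ \max_{(c,X)\in\mathcal X}\re\big(c-\tr(XZ)\big).
\]
By the minimax theorem, some convex combination $(c,X)=\sum_{k=1}^m p_k\,(c_k,c_k\rho_k)$ satisfies
\begin{equation}\label{eq:sep}
\re\tr(XZ)\le\re c-\Delta\qquad\text{for all }Z\in\mathcal Z.
\end{equation}
For $\psi=\sum_k a_k|k\rangle\in\mathbb C^m$ define $K_\psi=\sum_k a_k|k\rangle\otimes\sqrt{\rho_k}$. This is an environment, since $K_\psi^\dag K_\psi=\sum_k|a_k|^2\rho_k$. Take
\[
\psi_0=\sum_k c_k\sqrt{p_k}\,|k\rangle,\qquad \psi_1=\sum_k\sqrt{p_k}\,|k\rangle.
\]
Then $K_{\psi_1}^\dag K_{\psi_0}=X$ and $\ip{\psi_1}{\psi_0}=c$. By \eqref{eq:fid} and \eqref{eq:sep}, the fidelity in the statement is at most $|c|-\Delta$. Multiplying $\psi_0$ by a phase makes the inner product equal to $|c|$ and leaves $[\psi_0]$ unchanged.
\end{proof}

Thus the least $\epsilon$ for which $J_0,J_1$ are $\epsilon$-open bisimilar lies between $\Delta(J_0,J_1)$ and $2\Delta(J_0,J_1)$. The defect is also easy to evaluate.

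\begin{proposition}\label{prop:compute}\leavevmode
\begin{enumerate}[(i)]
\item For two channels, $\Delta=\min\max_{\|\psi\|=1}|\ip{\psi}{(I-V_1^\dag V_0)\psi}|$, where the minimum is over their Stinespring isometries with a common ancilla. Hence $\Delta\le\min\|I-V_1^\dag V_0\|\le2\Delta$.
\item For two processes, the least $\epsilon$ for which the semidefinite constraints
\[
\begin{pmatrix}J_0&Z\\Z^\dag&J_1\end{pmatrix}\ge0,\qquad Y_\pm\in\CL,\qquad Y_\pm+\re((1\pm i)Z)\ge0,\qquad \tr Y_\pm\le(\epsilon-1)D
\]
have a solution lies between $\Delta$ and $\sqrt2\,\Delta$. For sets of processes, add the constraints $J_b\in\CS_b$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) A factorisation $J_b=v_bv_b^\dag$ amounts to a list of Kraus operators $E_{b,k}$, the columns of $v_b$ being $\sum_i|i\rangle\otimes E_{b,k}|i\rangle$. Put $V_b=\sum_kE_{b,k}\otimes|k\rangle$. Then $\tr((\sigma\otimes I)v_0v_1^\dag)=\tr(\sigma^TV_1^\dag V_0)$. By convexity, the maximum over $\sigma$ in the defect is attained at a pure state. The last claim follows by polarisation.

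(ii) For a probe $\rho$, the number $w=\tr(\rho Z)=\ip{\sqrt\rho\,v_1}{\sqrt\rho\,v_0}$ has $|w|\le1$. Hence
\[
\max_\pm\big(1-\re((1\pm i)w)\big)=1-\re w+|\im w|
\]
lies between $|1-w|$ and $\sqrt2\,|1-w|$. By Lemma~\ref{lem:dual}, suitable $Y_\pm$ exist exactly when this quantity is at most $\epsilon$ for all probes.
\end{proof}

\subsection{An extensional characterisation}

An observer who runs $n$ sessions one after another ends with states of fidelity at least $1-2n\Delta$, by Proposition~\ref{prop:cert} and induction. This induction is not available when sessions are interleaved or have no definite order. We replace it by a complex interpolation between the two processes.

\begin{theorem}[Soundness]\label{thm:sound}
If an $n$-query test separates $\{J_0\}$ and $\{J_1\}$ with error $1/3$, then $n\,\Delta(J_0,J_1)>1/100$.
\end{theorem}
\begin{proof}
Let $\Delta=\Delta(J_0,J_1)$ and suppose that $n\Delta\le1/100$. Write $J_b=v_bv_b^\dag$, where $Z=v_0v_1^\dag$ has defect $\Delta$. For $z\in\mathbb C$ put
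\[
\alpha=\frac{1-z}2,\qquad\beta=\frac{1+z}2,\qquad v(z)=\alpha v_0+\beta v_1.
\]
As $\alpha+\beta=1$, every probe $\rho$ satisfies
\[
\tr\big(\rho\,v(z)v(z)^\dag\big)=1+2\re\big(\alpha\bar\beta\,(\tr(\rho Z)-1)\big)\le1+\tfrac12|1-z^2|\Delta.
\]
For $|z|=10$ the right side is at most $\kappa=1+51\Delta$. Lemma~\ref{lem:dual} then gives a process $J(z)$ with $v(z)v(z)^\dag\le\kappa J(z)$.

Let $\omega=\omega_0+\omega_1$, and consider the operator-valued polynomial
\[
\Psi(z)=\sqrt\omega\;v(z)^{\otimes n}=\sum_{k=0}^na_kz^k.
\]
Tensor powers preserve the order of positive operators. So for $|z|=10$ we have
\[
\|\Psi(z)\|_2^2\le\kappa^n\tr\big(\omega J(z)^{\otimes n}\big)=\kappa^n\le e^{0.51}<2.
\]
Averaging over this circle gives $\sum_k100^k\|a_k\|_2^2\le2$. By the Cauchy--Schwarz inequality,
\[
\|\Psi(1)-\Psi(-1)\|_2^2=4\,\Big\|\sum_{k\text{ odd}}a_k\Big\|_2^2\le8\sum_{k\ge1}100^{-k}=\frac8{99}<\frac19.
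\]
On the other hand, the probability of answer $a$ on $J_b$ is $\|\sqrt{\omega_a}\,v_b^{\otimes n}\|_2^2$. The triangle inequality and the bound on the error give
\[
\|\Psi(1)-\Psi(-1)\|_2^2=\sum_{a=0,1}\big\|\sqrt{\omega_a}\,(v_1^{\otimes n}-v_0^{\otimes n})\big\|_2^2\ge2\Big(\sqrt{\tfrac23}-\sqrt{\tfrac13}\Big)^2>\frac19.
\]
This is a contradiction.
\end{proof}

For completeness we must build a test from Proposition~\ref{prop:witness}. That proposition supplies a different input for each hypothesis, and the observer does not know which one to prepare. We will prepare two fixed linear combinations of these inputs in superposition. The next lemma converts the loss of fidelity into a relative phase between the two branches, whose sign identifies the hypothesis.

\begin{lemma}\label{lem:cayley}
Let $G$ be a positive definite operator, and let $u,v$ be unit vectors with $f=\ip uv\in[0,1]$. Put $\zeta=(-1+i)/\sqrt2$ and
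\[
U=(G-\bar\zeta)(G-\zeta)^{-1},\qquad s=2+\sqrt2f,\qquad \xi=\frac1s\,\ip{v-\bar\zeta u}{U(v-\zeta u)}.
\]
Then $U$ is unitary, $\|v-\zeta u\|^2=\|v-\bar\zeta u\|^2=s$, and
\begin{align}
\re\xi+\im\xi&\ge1+\frac{\sqrt2}s\big(f-\ip u{Gu}\big),\label{eq:c0}\\
\re\xi-\im\xi&\ge1+\frac{\sqrt2}s\big(f-\ip v{G^{-1}v}\big).\label{eq:c1}
\end{align}
\end{lemma}
\begin{proof}
The first two claims hold because $G$ is Hermitian and $f$ is real. Let $d=v-Gu$, so that
\[
v-\zeta u=(G-\zeta)u+d,\qquad v-\bar\zeta u=(G-\bar\zeta)u+d.
\]
Since $U-I=i\sqrt2\,(G-\zeta)^{-1}$, we have
\[
U(v-\zeta u)=(v-\bar\zeta u)+i\sqrt2\,(G-\zeta)^{-1}d.
\]
Take the inner product with $v-\bar\zeta u$ and use $(G-\bar\zeta)^\dag=G-\zeta$. This gives
\[
s(\xi-1)=i\sqrt2\,\big(\ip ud+y\big),\qquad\text{where } y=\ip d{(G-\zeta)^{-1}d}.
\]
Here $\ip ud=f-\ip u{Gu}$ is real. For each eigenvalue $g>0$ of $G$,
\[
\frac1{g-\zeta}=\frac{g+1/\sqrt2+i/\sqrt2}{|g-\zeta|^2},
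\]
so $\re y\ge\im y$. Therefore
\[
s(\re\xi+\im\xi-1)=\sqrt2\,\big(\ip ud+\re y-\im y\big)\ge\sqrt2\,\big(f-\ip u{Gu}\big),
\]
which is \eqref{eq:c0}.

Now exchange $u$ with $v$, and $G$ with $G^{-1}$. As $|\zeta|=1$, the unitary becomes $\bar\zeta^{\,2}U^\dag$, while
\[
u-\zeta v=-\zeta(v-\bar\zeta u),\qquad u-\bar\zeta v=-\bar\zeta(v-\zeta u).
\]
The phases cancel, so $\xi$ becomes $\ip{v-\zeta u}{U^\dag(v-\bar\zeta u)}/s=\bar\xi$. Inequality \eqref{eq:c0} for the exchanged data is thus \eqref{eq:c1}.
\end{proof}

It follows that every testing problem can be mapped to the problem of separating two caps of the unit disc.

\begin{proposition}\label{prop:caps}
Let $\CS_0,\CS_1\subseteq\CP$ be nonempty, compact and convex, with $\Delta=\Delta(\CS_0,\CS_1)>0$. There are operators $K_+,K_-$ such that $K_\pm^\dag K_\pm$ are probes and the function $\xi(J)=\tr(K_+JK_-^\dag)$ satisfies $|\xi|\le1$ on $\CP$ and
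\[
\re\xi+\im\xi\ge1+\frac\Delta3\ \text{ on }\CS_0,\qquad\re\xi-\im\xi\ge1+\frac\Delta3\ \text{ on }\CS_1.
\]
\end{proposition}
\begin{proof}
Take the environment and the vectors $\psi_0,\psi_1$ of Proposition~\ref{prop:witness}. The function
\[
h(G;J_0,J_1)=\tr\big(G\,\Phi_{J_0}[\psi_0]\big)+\tr\big(G^{-1}\Phi_{J_1}[\psi_1]\big)
\]
is convex in $G>0$ and affine in $(J_0,J_1)\in\CS_0\times\CS_1$. By the minimax theorem and \eqref{eq:alberti},
\[
\inf_G\max_{J_0,J_1}h\le2(f-\Delta).
\]
So there is a $G>0$ for which the positive numbers
\[
p=\max_{J\in\CS_0}\tr\big(G\,\Phi_J[\psi_0]\big),\qquad q=\max_{J\in\CS_1}\tr\big(G^{-1}\Phi_J[\psi_1]\big)
\]
satisfy $p+q\le2(f-5\Delta/6)$. Multiplying $G$ by $\sqrt{q/p}$ replaces both numbers by $\sqrt{pq}$. We may therefore assume that $p,q\le f-5\Delta/6$.

With $\zeta,U,s$ as in Lemma~\ref{lem:cayley}, define
\[
K_+=\frac1{\sqrt s}\,UK_{\psi_1-\zeta\psi_0},\qquad K_-=\frac1{\sqrt s}\,K_{\psi_1-\bar\zeta\psi_0}.
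\]
Both vectors in the subscripts have squared length $s$, so $K_\pm^\dag K_\pm$ are probes. Hence $\xi(J)=\ip{K_-\sqrt J}{K_+\sqrt J}$ is an inner product of unit vectors, and $|\xi(J)|\le1$.

Fix $J\in\CP$, and put $u=K_{\psi_0}\sqrt J$ and $v=K_{\psi_1}\sqrt J$. By \eqref{eq:iso}, these are unit vectors in the Hilbert space of operators, with $\ip uv=f$. Let $G$ act on that space by left multiplication. The number $\xi$ of Lemma~\ref{lem:cayley} is then $\xi(J)$.

If $J\in\CS_0$ then $\ip u{Gu}\le p$, and if $J\in\CS_1$ then $\ip v{G^{-1}v}\le q$. Finally $\sqrt2/s\ge\sqrt2-1>2/5$. The claims follow from \eqref{eq:c0} and \eqref{eq:c1}, as $\frac25\cdot\frac56=\frac13$.
\end{proof}

\begin{theorem}[Completeness]\label{thm:complete}
Let $\CS_0,\CS_1\subseteq\CP$ be nonempty, compact and convex, with $\Delta=\Delta(\CS_0,\CS_1)>0$. For every $0<\delta\le1/3$, some parallel test with at most $7200\ln(1/\delta)/\Delta$ queries separates them with error $\delta$.
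\end{theorem}
\begin{proof}
Take $K_\pm$ from Proposition~\ref{prop:caps}, and let $\rho_\pm=K_\pm^\dag K_\pm$. A \emph{block} of length $k$ is the $k$-query test with outcomes $\pm1$ and operators
\[
E_\pm=\tfrac14\big(K_+^{\otimes k}\pm iK_-^{\otimes k}\big)^\dag\big(K_+^{\otimes k}\pm iK_-^{\otimes k}\big).
\]
Expanding the product gives
\[
E_++E_-=\tfrac12\big(\rho_+^{\otimes k}+\rho_-^{\otimes k}\big),\qquad\tr(E_\pm J^{\otimes k})=\tfrac12\big(1\pm\im(\xi(J)^k)\big).
\]
So a block is a parallel test, and its outcome has mean $\im(\xi(J)^k)$.

Put $\epsilon=\Delta/3$ and $\ell=\lceil\log_2(1/\epsilon)\rceil$. For each $j=0,\dots,\ell$, run
\[
m_j=\big\lceil200\ln(2^{\ell-j+2}/\delta)\big\rceil
\]
independent blocks of length $2^j$, and let $\hat y_j$ be the average of their outcomes. Find the least $j$ with $|\hat y_j|\ge1/10$. Answer $0$ if this $\hat y_j$ is positive, and answer $1$ if it is negative or there is no such $j$. The whole test is parallel, since the sum of its two operators is a tensor product of operators $E_++E_-$.

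We first bound the error. Let $J\in\CS_0$, $\xi=\xi(J)$ and $y_j=\im(\xi^{2^j})$. From $|\xi|\le1$ and $\re\xi+\im\xi\ge1+\epsilon$, we see that $\re\xi$ and $\im\xi$ are both at least $\epsilon$. Thus $\xi=|\xi|e^{i\theta}$ with $\epsilon\le\theta<\pi/2$, and
\[
|\xi|\ge\frac1{\cos\theta+\sin\theta}\ge\frac1{1+\theta}\ge e^{-\theta}.
\]
Let $j^*$ be the least $j\ge0$ with $2^j\theta\ge\pi/4$. Then $j^*\le\ell$, and $x=2^{j^*}\theta$ lies in $[\pi/4,\pi/2]$. Consequently $y_j\ge0$ for all $j\le j^*$, and
\[
y_{j^*}\ge e^{-x}\sin x\ge e^{-\pi/2}>\frac15.
\]
By Hoeffding's inequality, $|\hat y_j-y_j|\ge1/10$ has probability at most
\[
2e^{-m_j/200}\le2^{-(\ell-j+1)}\delta.
\]
So with probability at least $1-\delta$, every $\hat y_j$ differs from $y_j$ by less than $1/10$. In that case $\hat y_j>-1/10$ for all $j\le j^*$, and $\hat y_{j^*}>1/10$, so the answer is $0$. For $J\in\CS_1$, the same argument applies to $\bar\xi$ and all signs are reversed.

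It remains to count the queries. With $t=\ell-j$, their number is
\[
\sum_{j=0}^\ell2^jm_j\le2^\ell\sum_{t\ge0}2^{-t}\Big(1+200\ln\frac1\delta+200(t+2)\ln2\Big)=2^\ell\Big(2+1200\ln2+400\ln\frac1\delta\Big).
\]
This is at most $1200\cdot2^\ell\ln(1/\delta)$ because $\delta\le1/3$. Finally, $2^\ell\le6/\Delta$.
\end{proof}

Physically, a block uses a qubit in the state $|+\rangle$ to select, coherently, which of two observers interacts with each of the $k$ sessions. Their final memories are discarded and the qubit is measured. If the sessions are run one at a time, a single qubit of quantum memory between them is enough.

Applying Theorem~\ref{thm:sound} to a closest pair of processes, we obtain the main result.

\begin{theorem}\label{thm:main}
Let $\CS_0,\CS_1\subseteq\CP$ be nonempty, compact and convex, and let $\Delta=\Delta(\CS_0,\CS_1)$. For every $0<\delta\le1/3$,
\[
\frac1{100\Delta}\ \le\ Q_\delta(\CS_0,\CS_1)\ \le\ Q_\delta^{\rm par}(\CS_0,\CS_1)\ \le\ \frac{7200\ln(1/\delta)}\Delta,
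\]
where all four terms are infinite if $\Delta=0$. In particular, up to universal constant factors, $Q_{1/3}(\CS_0,\CS_1)$ equals both $Q^{\rm par}_{1/3}(\CS_0,\CS_1)$ and $\max_{J_0\in\CS_0,J_1\in\CS_1}Q_{1/3}(\{J_0\},\{J_1\})$.
\end{theorem}

\begin{corollary}\label{cor:gap}
For $0<\delta\le1/3$, the supremum of $Q^{\rm par}_\delta/Q_\delta$ over all such pairs of sets with $\Delta>0$, in all dimensions, is $\Theta(\log(1/\delta))$.
\end{corollary}
\begin{proof}
The upper bound is Theorem~\ref{thm:main}. For the lower bound, Harrow et al.\ \cite{HHLW} give two channels that two adaptive queries distinguish without error. Salek, Hayashi and Winter \cite{SHW} prove that, for this pair, every non-adaptive test with $n$ queries has error at least $2^{-O(n)}$.
\end{proof}

\subsection{Estimation}

Let $\CS\subseteq\CP$ be nonempty, compact and convex, and let $\varphi:\CP\to\mathbb R$ be affine. Typical examples of $\varphi$ are the average fidelity with a target gate and the acceptance probability of a fixed protocol.

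An \emph{$n$-query estimator} is defined like a test, but has finitely many real answers. Let $\mathrm{err}(n)$ be the infimum of the numbers $\eta$ such that some $n$-query estimator, on every $J\in\CS$, answers within $\eta$ of $\varphi(J)$ with probability at least $2/3$. Following Donoho and Liu \cite{DL}, define the modulus
\[
\mu(t)=\max\{\varphi(J_1)-\varphi(J_0) : J_0,J_1\in\CS,\ \Delta(J_0,J_1)\le t\}.
\]

\begin{theorem}\label{thm:est}
For every $n\ge1$,
\[
\frac{\mu(1/n)}{200}\le\mathrm{err}(n)\le180000\,\mu(1/n).
\]
The upper bound is attained by a sequence of parallel tests linked only by classical feedback.
\end{theorem}
\begin{proof}
The function $\mu$ is nonnegative and nondecreasing. It is concave because $\Delta$ is jointly convex. Hence $\mu(ct)\le c\,\mu(t)$ for $c\ge1$.

For the lower bound, take a pair $J_0,J_1$ attaining $g=\mu(1/(100n))\ge\mu(1/n)/100$. Suppose that an estimator has accuracy $\eta<g/2$. Comparing its answer with the midpoint of $\varphi(J_0)$ and $\varphi(J_1)$ separates the two processes with error $1/3$. This contradicts Theorem~\ref{thm:sound}.

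For the upper bound, let $t=60000/n$ and $\eta=\mu(t)$. If $\eta=0$ then $\mu(1)=0$, so $\varphi$ is constant on $\CS$ and there is nothing to prove. Otherwise put $\lambda_k=6\eta(3/2)^k$, and start with an interval of length $\lambda_K$ that contains $\varphi(\CS)$.

For $k=K,\dots,1$, given the current interval $[a,a+\lambda_k]$, test
\[
\CS_0=\{J\in\CS:\varphi(J)\le a+\lambda_k/3\}\quad\text{against}\quad\CS_1=\{J\in\CS:\varphi(J)\ge a+2\lambda_k/3\}
\]
with error $4^{-k}$. If one of the sets is empty, answer with the index of the other and make no query. Remove the top third of the interval on answer $0$, and the bottom third on answer $1$.

The value $\varphi(J)$ is lost only when a test errs, which has total probability at most $\sum_{k\ge1}4^{-k}=1/3$. Otherwise the midpoint of the last interval is within $3\eta\le180000\,\mu(1/n)$ of it.

At stage $k$ we have $\lambda_k/3>(3/2)^k\eta\ge\mu((3/2)^kt)$. So $\Delta(\CS_0,\CS_1)>(3/2)^kt$ whenever both sets are nonempty. By Theorem~\ref{thm:complete}, the total number of queries is at most
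\[
\frac{7200\ln4}t\sum_{k\ge1}k\Big(\frac23\Big)^k=\frac{43200\ln4}t\le n.\qedhere
\]
\end{proof}

\section{Examples}\label{sec:ex}

We first recover two familiar cases. If the process has no input, the only probe is $I$, and $\Delta=1-F$ by \eqref{eq:fid}. Two pure states at an angle $\theta\in(0,1]$ thus have $\Delta=1-\cos\theta$. For the unitary channels given by $I$ and $\mathrm{diag}(e^{i\theta},e^{-i\theta})$, Proposition~\ref{prop:compute} gives
\[
\Delta=\min_{|c|\le1}\max_\pm|1-ce^{\pm i\theta}|=\sin\theta.
\]
Both pairs have diamond distance $2\sin\theta$, yet their query complexities are $\Theta(1/\theta^2)$ and $\Theta(1/\theta)$.

Next suppose that both unitary channels erase their qubit with probability $\gamma\le1/2$. The operators $V_1^\dag V_0$ are now
\[
(1-\gamma)\,c\,\mathrm{diag}(e^{-i\theta},e^{i\theta})+\gamma C,\qquad|c|\le1,\quad\|C\|\le1.
\]
We may take $C$ diagonal and, by convexity and symmetry, $c$ real. So $\Delta+\gamma$ is the distance from $e^{i\theta}$ to the segment $[\gamma-1,1-\gamma]$. This gives $\Delta=\Theta(\theta^2/(\gamma+\theta))$. The query complexity is therefore $\Theta(1/\theta+\gamma/\theta^2)$, uniformly in both parameters and for every causal structure.

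For a composite hypothesis, consider a quantum line that is either ideal or subject to an unknown attack. Suppose that the attacks form a compact convex set of channels, each at diamond distance at least $\eta$ from the identity. For an attack $\CN$ with Kraus operators $E_k$, an optimal overlap with the identity yields an operator $E=\sum_kc_kE_k$ with $\sum_k|c_k|^2\le1$ and $\|I-E\|\le2\Delta$. The map $\CN-E(\cdot)E^\dag$ is completely positive and $\|E\|\le1$. Hence
\[
\eta\le\|\CN-\mathrm{id}\|_\diamond\le\|I-E^\dag E\|+2\|I-E\|\le4\|I-E\|\le8\Delta.
\]
A single parallel test with $O(\log(1/\delta)/\eta)$ queries thus detects every attack in the set, in any dimension.

Convexity cannot be dropped, even classically. The uniform distribution on $d$ points has defect $1-1/\sqrt2$ from each distribution that is uniform on half of them. By the birthday bound, separating it from all of these at once takes $\Omega(\sqrt d)$ samples.

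\section{Conclusion and related work}\label{sec:con}

We have shown that a quantitative version of the open bisimulation of Deng and Feng \cite{DF} is sound and complete, up to constant factors, for bounded-error testing between convex sets of quantum processes. The separation of a ground condition from closure under super-operators is theirs. Their results concern exact equivalence of nondeterministic processes and do not count queries.

Following the fidelity of two different inputs through one use of a channel goes back to Duan, Feng and Ying \cite{DFY}. It also underlies the amortised divergences of Wilde et al.\ \cite{WBHK}. Lower bounds obtained by optimising over Kraus representations originate in metrology \cite{FI,Kurd}, and were developed for discrimination by Yuan and Fung \cite{YF} and Huang et al.\ \cite{HMNW}. For sequential tests of two channels, Theorem~\ref{thm:sound} is essentially a bound of this known kind. What we add on that side is its validity for interleaved sessions and indefinite causal order. The matching upper bound, Theorem~\ref{thm:complete}, is our main contribution.

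The closest achievability result that we know is that of Zhou and Jiang \cite{ZJ}. They reduce a smooth one-parameter family of channels to a dephasing qubit by error correction, and attain the optimal Fisher information asymptotically. Kurdzia{\l}ek et al.\ \cite{Kurd} showed that adaptivity brings no asymptotic gain in that setting. Proposition~\ref{prop:caps} is also a reduction to a dephasing qubit. It needs no smoothness and no limit in the number of queries, and it treats whole convex sets of multi-round processes.

In the asymmetric setting, Fang et al.\ \cite{FFRS} proved that adaptivity does not improve the Stein exponent of two channels. Bergh et al.\ \cite{BDSW} gave a finite version, with polynomial overhead and channel-dependent constants. Composite hypotheses and multi-round processes have been studied at the level of error exponents in \cite{BDS} and \cite{Hirche}. These results do not determine the number of queries at bounded error.

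Three ingredients of our tests have antecedents. Encoding an observable in a phase through a Cayley transform is reminiscent of the mean estimation algorithm of Kothari and O'Donnell \cite{KO}. The schedule of block lengths and repetitions follows the non-adaptive phase estimation of Higgins et al.\ \cite{Higgins}. The passage from tests to estimators is due to Donoho and Liu \cite{DL}.

We have not optimised the constants. For small $\delta$, our bounds determine $Q_\delta$ only up to the factor $\log(1/\delta)$. No bound in terms of $\Delta$ alone can do better, since that factor is needed for states and not for unitary channels \cite{Cheng,Acin}. Finding an invariant that determines $Q_\delta$ for all $\delta$ at once remains open.

\end{document}
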